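# Topological transitivity of the two-dimensional Euler equations in the energy norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every flat two-torus, any two velocity fields with the same energy and momentum are joined, up to an arbitrarily small $L^2$ error, by a smooth solution of the unforced Euler equations. Consequently every non-constant steady flow is nonlinearly unstable in the energy norm, every $L^2$-continuous first integral is a function of energy and momentum, and a Baire-generic mean-zero flow is dense in its energy sphere.

## 1. Introduction

Consider the Euler equations on a flat torus $\mathbb T=\mathbb R^2/\Gamma$:
$$\partial_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0 .$$
Smooth data give global smooth solutions, which depend continuously on the data [MB]. These conserve the mean and the $L^2$ norm of $u$. A *shell* is a set of all divergence-free $L^2$ fields with a given mean and norm.

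Arnold's method [A] proves stability of steady flows under perturbations whose *vorticity* is small. It was developed by Burton [Bu] and sharpened by Wang, Zuo and their coauthors [WZ1, WWZ], and it now works in every $L^p$, $1<p<\infty$. On a flat torus it gives orbital stability of the first Laplacian eigenstates; see [WZ2, WWZh] and the references there.

Does any stability survive if the perturbation merely has small *energy*? More generally, which states can be reached from near a given one? Shnirelman [S1] raised these questions and expected instability. The closest results I know are the following.

* Shnirelman treated the weaker problem in which an arbitrarily small **external force** is allowed. He connected parallel flows of equal energy and momentum [S1], and announced small-force controllability on the torus [S2].
* Without force, energy-norm instability is known for linearly unstable flows [L]. For certain shear flows it also follows by reversing time in inviscid damping [BM].
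* Convex integration produces very flexible **weak** solutions [DS].
* Galeati [G] proved well-posedness for Baire-generic $L^2$ data. Suleiman [Su] found weak-$*$ dense orbits for a one-dimensional scale-invariant reduction of the equations.

We answer both questions on the torus, with smooth solutions and no force.

**Theorem 1.** *Let $u_0,u_1$ be smooth fields in the same shell. There are $C$ and $T_0$ such that for every $T\ge T_0$ some smooth Euler solution $u$, with the same mean, satisfies*
$$\|u(0)-u_0\|_{L^2}+\|u(T)-u_1\|_{L^2}\le C\,T^{-1/144}.$$

Call a weak solution *admissible* if it is weakly continuous in $L^2$ and $\|u(t)\|_{L^2}\le\|u(0)\|_{L^2}$ for $t\geq0$.

**Corollary.**

1. *No nonempty closed proper subset of a shell is Lyapunov stable in $L^2$ for smooth solutions. In particular, a steady flow is $L^2$-stable, even up to translations, only if it is constant.*
2. *Every $L^2$-continuous functional conserved by smooth solutions is a function of energy and momentum.*
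3. *Let $\Sigma$ be a shell of mean-zero fields. For a residual set of data in $\Sigma$ there is a unique global admissible solution. It stays in $\Sigma$, and every point of $\Sigma$ is a strong $L^2$ limit of $u(t_n)$ for some $t_n\to\infty$.*

The perturbations have large vorticity, so there is no conflict with Arnold's theorems. The exponent is not optimized. Domains with boundary are not treated.

**Idea of the proof.** We first join $u_0$ to $u_1$ using a weak force that does no work (§3). We replace this path by many weak point vortices, the *carriers* (§4). The force is then supplied from inside the fluid by one tiny, very fast vortex dipole of negligible energy. It bounces from carrier to carrier and displaces each one that it hits.

A topological argument shows that the dipole can follow a prescribed itinerary (§7). We choose the itinerary so that the averaged dynamics has a polynomial shadowing constant (§5). Smooth cores stay concentrated for long enough (§6), and Brouwer's theorem selects the initial datum (§8).

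Several ingredients have precedents. The constrained Navier–Stokes flow in §3 is of the type studied in [CPR]. The eigenvalue count in §5 is modelled on Wegner's estimate [W]. Section 6 adapts ideas of Meyer [M] and Marchioro–Pulvirenti [MP]. Section 7 uses the classical three-vortex integrals [Ar] and is in the spirit of near-collision chains in celestial mechanics [BoM]. Control of point vortices by one externally driven vortex appears in [DG].

## 2. Conventions

The symmetries $u\mapsto c+u(t,x-ct)$ and $u\mapsto\lambda u(\lambda t,x)$, and a dilation, reduce Theorem 1 to the case
$$|\mathbb T|=1,\qquad \textstyle\int u_0=\int u_1=0,\qquad\|u_0\|_2=\|u_1\|_2=1.$$
The case of constant fields is trivial. The first symmetry replaces $u_1$ by a $T$-dependent translate. This is harmless, because all constants will depend only on $\Gamma$ and on a bound for the $H^5$ norms of $u_0,u_1$.

Identify $\mathbb R^2$ with $\mathbb C$, and put $\langle a,b\rangle=\operatorname{Re}a\bar b$ and $\nabla=\partial_1+i\partial_2$. Let $G$ be the mean-zero Green function, $-\Delta G=\delta-1$. The velocity with vorticity $\omega$ is $K*\omega$, where $K=-i\nabla G$. Near $0$,
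$$K=K_0+K_1,\qquad K_0(x)=\frac{i}{2\pi\bar x},\qquad K_1\text{ smooth and odd}.$$

Throughout, $T$ is large and
$$g=T^{-1/72},\qquad d=e^{-1/g},\qquad R=d^{-1/4}.$$
The dipole will have circulations $\pm g$ and width about $d$. We write $\tilde O(X)$ for a quantity bounded by $g^{-C}X$. Thus $\tilde O(d^a)=o(d^b)$ whenever $a>b$. All estimates are uniform in the times, indices and parameters that occur.

## 3. A path with a weak force

Let $\mathbb P$ be the Leray projection.

**Proposition 2.** *There is a continuous, piecewise smooth path $U(t)$, $0\le t\le T$, of smooth mean-zero divergence-free fields with $\|U\|_2=1$, going from $u_0$ to $u_1$, such that $f=\partial_tU+\mathbb P(U\cdot\nabla U)$ satisfies*
$$\|f\|_2=O(g^3),\qquad \|U\|_{H^5}+\|f\|_{H^3}=\tilde O(1).$$

*Proof.* Put $\nu=g^9$, so that $T=\nu^{-8}$. Starting from a smooth unit field bounded in $H^5$, solve
$$\partial_tU+\mathbb P(U\cdot\nabla U)=\nu(\Delta U+\lambda U),\qquad\lambda=\|\nabla U\|_2^2/\|U\|_2^2 .$$
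Local existence is standard, and the bounds below make the solution global. We have
$$\|U\|_2=1,\qquad\dot\lambda=-2\nu\|\Delta U+\lambda U\|_2^2. \tag{1}$$
So $\Omega=\operatorname{curl}U$ is bounded in $L^2$. Next,
$$\tfrac14\tfrac d{dt}\|\Omega^2\|_2^2=\nu\big(-\tfrac34\|\nabla(\Omega^2)\|_2^2+\lambda\|\Omega^2\|_2^2\big).$$
Nash's inequality gives $\|\Omega^2\|_2^2\le C\|\nabla(\Omega^2)\|_2+C$. Hence $\|\Omega\|_4$ and $\|\nabla U\|_4$ are $O(1)$.

By interpolation, $\|\nabla\Omega\|_2^2\le C\|\Delta\Omega\|_2$ and $\|\nabla\Omega\|_{8/3}^2\le C\|\Delta\Omega\|_2^{5/4}$. Therefore
$$\tfrac12\tfrac d{dt}\|\nabla\Omega\|_2^2\le-\nu\|\Delta\Omega\|_2^2+C\nu\|\Delta\Omega\|_2+C\|\Delta\Omega\|_2^{5/4}.$$
This gives $\|\nabla\Omega\|_2=O(\nu^{-2/3})$, so $\|f\|_2=O(\nu^{1/3})=O(g^3)$.

In the $H^5$ energy estimate the nonlinear term is at most $C\|U\|_\infty\|U\|_{H^5}\|U\|_{H^6}\le C\|U\|_{H^6}^{19/10}$, by interpolation with $H^1$. Hence $\|U\|_{H^5}=O(\nu^{-10})$.

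By (1), $\|\Delta U+\lambda U\|_2=O(\nu^3)$ at some time $t\le\nu^{-7}$. Expanding in eigenfields of $-\Delta$, we find a unit eigenfield $\phi$, with eigenvalue $\lambda_*$, such that
$$|\lambda-\lambda_*|+\|U-\phi\|_{H^2}=O(\nu^3).$$
Eigenfields are steady Euler flows. So the normalized segment from $U$ to $\phi$, traversed in unit time, needs a force $O(\nu^3)$.

Suppose $\lambda_*$ is not the first eigenvalue. Move in the same way, with force $O(\nu)$, to $\sqrt{1-\nu^2}\,\phi+\nu\phi_1$, where $\phi_1$ is a unit first eigenfield. This lowers $\lambda$ by at least $c\nu^2$. Repeating the procedure therefore leads to a strictly smaller eigenvalue. After $O(1)$ repetitions we reach the first eigenspace.

Do the same starting from $-u_1$, and reverse that path by $U(t)\mapsto-U(-t)$. The unit sphere of the first eigenspace is connected and consists of steady flows, so we can join the two paths along it at speed $\nu$. The total time is $O(\nu^{-7})$. We spend the remaining time at a steady flow. ∎

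## 4. The carriers

For $z\in\mathbb C^N$ and $\gamma>0$ let
$$H(z)=\frac{\gamma^2}2\sum_{j\ne k}G(z_j-z_k).$$
Point vortices of circulation $\gamma$ move by $\dot z=-\frac i\gamma\nabla H$. The points of $z_j+\Gamma$ are the *lifts* with label $j$.

Fix a constant $B_0$, chosen in §5 in terms of $\Gamma$. A set of two or three labels is *$\vartheta$-degenerate* if it is the set of labels of three distinct lifts forming a triangle with sides at most $B_0$ and area at most $\vartheta$.

**Proposition 3.** *There are $N$ and $\gamma,r,\vartheta>0$ with $N,\gamma^{-1},r^{-1},\vartheta^{-1}=\tilde O(1)$ and $\gamma\le N\gamma^2\le g^3$, and a piecewise $C^1$ path $z^*:[0,T]\to\mathbb C^N$ of speed $\tilde O(1)$, such that at all times:*

* **(a)** *the $z_j^*$ are at least $r$ apart in $\mathbb T$;*
* **(b)** *$|H(z^*)-\frac12|\le g^3$;*
* **(c)** *$b:=\dot z^*+\frac i\gamma\nabla H(z^*)$ satisfies $\sum b_j=0$ and $\gamma\sum|b_j|=O(g^3)$;*
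* **(d)** *$\|\gamma\sum\delta_{z_j^*}-N\gamma-\operatorname{curl}U\|_{H^{-3}}\le g^3$;*
* **(e)** *some label belongs to no $\vartheta$-degenerate set.*

*Proof.* Let $\Omega=\operatorname{curl}U$, $M=1+2\sup|\Omega|$, $\rho=1+\Omega/M$ and $v=if/(M\rho)$. Then $\frac12\le\rho\le\frac32$, and
$$\partial_t\rho+\operatorname{div}(\rho(U+v))=0,\qquad\textstyle\int\rho(U+v)=0.$$
Let $\Lambda=\tilde O(1)$ bound $M$, $T$, and the $C^1$ and $H^3$ norms of $U+v$ and $|v|^2$.

Let $X_1,\dots,X_N$ be trajectories of $U+v$ with independent initial points of density $\rho(0)$. At each time they are independent with density $\rho(t)$. Let $\mu$ be their empirical measure and $d_{jk}$ their distances in $\mathbb T$. Put $\gamma=M/N$.

Choose $h,\eta,1/N,r,\vartheta$, in this order, each comparable to a sufficiently high power of $g$. We claim that with probability $1-o(1)$ the following hold for all $t\le T$:

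1. $N^{-2}\sum_{j\ne k}d_{jk}^{-1}\mathbf 1_{d_{jk}\le h}\le h^{1/2}$;
2. $\|\mu-\rho\|_{H^{-3}}\le\eta$;
3. all $d_{jk}\ge r$;
4. there is at most one $\vartheta$-degenerate set.

Distances change by a factor of at most $3$ in time $1/\Lambda$. Markov's inequality on a time grid of this mesh shows that 1 and 3 fail with probabilities $O(\Lambda^2h^{1/2})$ and $O(\Lambda^2N^2r^2)$.

For 2, note that $\mathbb E\|\mu-\rho\|_{H^{-3}}^2\le C/N$ and that $\mu-\rho$ is $C\Lambda$-Lipschitz in time in $H^{-3}$. A grid of mesh $c\eta/\Lambda$ gives failure probability $O(\Lambda^2\eta^{-3}N^{-1})$.

For 4, use a grid of mesh $c\vartheta/\Lambda$. At a grid time, let $E_A$ be the event that the points with labels in $A$ are $r$-separated and that $A$ is degenerate with thresholds $B_0+1$ and $2\vartheta$. Given all the other points, $E_A$ confines any one point of $A$ to $O(1)$ strips of bounded length and width $O(\vartheta/r)$. Of two distinct sets, one has a label that the other lacks. Hence $\Pr(E_A\cap E_{A'})=O(\vartheta^2/r^2)$ for $A\neq A'$. So the probability that 3 holds and 4 fails is $O(\Lambda^2N^6\vartheta/r^2)$. This proves the claim.

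Fix such trajectories. Smoothing the logarithm in $|x|\le h$ gives a function $G_h$ whose derivatives of any fixed order are $O(h^{-C})$, with
$$|G-G_h|+|\nabla(G-G_h)|\le C|x|^{-1}\mathbf 1_{|x|\le h}.$$
We have $U=MK*\rho$ and $M^2\iint G\rho\rho=1$. So 1 and 2 give
$$|H(X)-\tfrac12|+\gamma\sum_j\Big|U(X_j)-\gamma\sum_{k\ne j}K(X_j-X_k)\Big|\le CM^2\big(h^{1/2}+h^{-C}(\eta+N^{-1})\big)\le g^3 .$$
By Cauchy–Schwarz and 2,
$$\gamma\sum|v(X_j)|\le M\Big(\int|v|^2\rho+\Lambda\eta\Big)^{1/2}=O(g^3).$$
The mean velocity of the $X_j$ is $O(\Lambda\eta)$. Subtract its time integral, which is $O(\Lambda^2\eta)$, from every $X_j$, and call the result $z^*$. Then $\sum b_j=0$, and (a)–(e) follow. ∎

## 5. The averaged system

Divide $[0,T]$ into *slots* $[s_l,s_{l+1}]$, $0\le l<L$, of equal length $\Delta\in[d^{1/2},2d^{1/2}]$. For each slot choose a label $j_*$, its *hub*, as in (e) at time $s_l$.

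Let $D_0\ge1$ be such that every point of $\mathbb C$ is within $D_0$ of $\Gamma$. Put $B_1=100D_0$. Let $B_2$ be a large absolute multiple of $B_1$, fixed below, and put $B_0=4B_2$. For each $j\ne j_*$, each $B\in\{B_1,B_2\}$ and each cube root of unity $\varpi$, choose $k\in\Gamma$ with
$$|z^*_j(s_l)-z^*_{j_*}(s_l)+k-B\varpi|\le D_0.$$
The segment from $z_{j_*}$ to $z_j+k$ is a *leg* $\alpha$ of the slot, with length $\ell_\alpha(z)=|z_j+k-z_{j_*}|$. Each $j\ne j_*$ thus has three short and three long legs.

The *tube* of the slot is the ball $|z-z^*(s_l)|\le d^{1/10}$. By (a) and (e):

> **(T)** In the tube, the carriers are at least $r/2$ apart, and each leg is at distance at least $\vartheta/B_0$ from all lifts other than its endpoints.

Put
$$m(z)=\exp\big(-2\pi(H(z)-\tfrac12)/g^2\big).$$
In the tube $m=1+o(1)$, and the first three derivatives of $m$ are $\tilde O(1)$. Let $\mathcal X=\{\xi\in\mathbb C^N:\sum\xi_j=0\}$, regarded as a real Hilbert space.

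**Lemma 4.** *There are piecewise continuous weights $0\le c_\alpha(s)=\tilde O(1)$ on the legs of the slot containing $s$, such that $\mathcal A(z,s)=m(z)\sum_\alpha c_\alpha(s)\ell_\alpha(z)$ satisfies*
$$\dot z^*=i\nabla\mathcal A(z^*,s),\qquad\mathcal A(z^*,s)=\frac{g^2}{2\pi\gamma}.\tag{2}$$
*Moreover, the operator $\mathcal L=i\frac d{ds}+D^2\mathcal A(z^*(s),s)$ on $T$-periodic $\mathcal X$-valued functions is invertible, and $\|\mathcal L^{-1}\|_{L^2\to L^\infty}=\tilde O(1)$.*

Since $\mathcal A$ is translation invariant, its gradient and Hessian take values in $\mathcal X$.

*Proof.* We have $\nabla m=-2\pi g^{-2}m\nabla H$. So (2) holds provided that, at $z^*(s)$,
$$\sum c_\alpha\nabla\ell_\alpha=-\frac{ib}m,\qquad\sum c_\alpha\ell_\alpha=\frac{g^2}{2\pi\gamma m}.\tag{3}$$
For a leg ending at $j$, the gradient $\nabla_j\ell_\alpha$ is its unit direction $e_\alpha$. The three short directions are close to the cube roots of unity. So the $j$-th component of the first equation has a nonnegative solution of size $O(|b_j|)$. The hub component then holds because $\sum b_j=0$. By (c), these weights contribute only $O(g^3/\gamma)$ to the second sum. This leaves a positive deficit comparable to $g^2/\gamma$.

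Each triple of legs, short or long, carries unique positive weights $a_\alpha$ with $\sum a_\alpha e_\alpha=0$ and $\sum a_\alpha\ell_\alpha=1$. They are comparable to $1/B$. The Hessian of $\sum a_\alpha\ell_\alpha$ is the quadratic form
$$\sum\frac{a_\alpha}{\ell_\alpha}\langle\xi_j-\xi_{j_*},ie_\alpha\rangle^2\asymp B^{-2}|\xi_j-\xi_{j_*}|^2,$$
with absolute constants. Fix $B_2/B_1$ so large that the short form is at least twice the long one.

Share the deficit equally among the $j\ne j_*$. Supply a fraction $\mu\in[0,1]$ of each share by a multiple of the short weights $a_\alpha$, and the rest by the long ones. Then (3) holds for every $\mu$. Because both sums in (3) are independent of $\mu$,
$$\mathcal L=\mathcal L_0+\mu V(s),$$
where $V$ is $m$ times the weighted difference of the short and long Hessians. On $\mathcal X$ we have $\sum_j|\xi_j-\xi_{j_*}|^2\ge|\xi|^2$. Thus $V>0$, and $V,V^{-1}=\tilde O(1)$.

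The operator $\mathcal B=V^{-1/2}\mathcal L_0V^{-1/2}$ is self-adjoint. If $V^{1/2}\xi$ lies in its spectral subspace for $[-2,2]$, then $\|\xi'\|_2\le\Lambda\|\xi\|_2$ for some $\Lambda=\tilde O(1)$. A nonzero $\xi$ with this property cannot be orthogonal to all Fourier modes of frequency at most $\Lambda$. So the subspace has dimension at most $n_0=2N(1+\Lambda T/\pi)=\tilde O(1)$.

Hence some $\mu\in[0,1]$ satisfies $\operatorname{dist}(-\mu,\operatorname{spec}\mathcal B)\ge1/(3n_0)$. For this $\mu$, the operator $\mathcal L=V^{1/2}(\mathcal B+\mu)V^{1/2}$ has an inverse of norm $\tilde O(1)$ on $L^2$. The equation then bounds $\xi'$ in $L^2$, and hence $\xi$ in $L^\infty$. ∎

Let $\Phi_l$ be the flow map of $dz/ds=i\nabla\mathcal A(z,s)$ across slot $l$.

**Lemma 5 (shadowing).** *To each sequence $\varepsilon=(\varepsilon_l)_{l<L}$ in $\mathbb C^N$ with $|\varepsilon_l|\le d^{1/6}\Delta$ one can assign, continuously, a point $\Theta(\varepsilon)$ such that the sequence*
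$$\hat q_0=\Theta(\varepsilon),\qquad \hat q_{l+1}=\Phi_l(\hat q_l)+\varepsilon_l$$
*satisfies $|\hat q_l-z^*(s_l)|\le d^{1/7}$ for all $l\le L$.*

*Proof.* Let $E(s)=\sum_{s_{l+1}\le s}\varepsilon_l=\tilde O(d^{1/6})$. The function $z^*+E+\xi$ solves the differential equation inside each slot if
$$\mathcal L\xi=D^2\mathcal A(z^*)\xi-\nabla\mathcal A(z^*+E+\xi)+\nabla\mathcal A(z^*).$$
On the ball $\|\xi\|_\infty\le\frac12d^{1/7}$, the right side is $\tilde O(d^{1/6})$ and has Lipschitz constant $\tilde O(d^{1/7})$. Lemma 4 and the contraction principle give a periodic $H^1$ solution $\xi$, depending continuously on $\varepsilon$. Put $\Theta(\varepsilon)=z^*(0)+\xi(0)$. ∎

## 6. Smooth vortex cores

Fix a smooth, radial, nonincreasing probability density supported in the unit disc. A *core of radius $a$* is a translate of its rescaling to radius $a$, with mass one.

**Lemma 6.** *Let $\Lambda$ be large, $a\le\Lambda^{-40}$ and $\varrho=a^{1/5}$. Let $\rho$, initially a core of radius $a$, be transported in the plane by $K_0*\rho+F$ during a time interval $[0,t_0]$ with $t_0\le\Lambda$. Let $c(t)$ be its centre of mass. Suppose that $\operatorname{supp}\rho\subset\bar B(c,\varrho)$, and that on $B(c,2\varrho)$*
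$$\operatorname{div}F=0,\qquad|F|+|\nabla F|+|\nabla^2F|+|\partial_t\nabla F|\le\Lambda.$$
*Then $\operatorname{supp}\rho\subset B(c,\varrho/2)$ on $[0,t_0]$.*

*Proof.* Use the coordinate $X=x-c(t)$, and let $I=\sup_t\int|X|^2\rho$. Define $\Psi$ by $-i\nabla\Psi=F(c+X)-F(c)$ and $\Psi(0)=0$. Since $\dot c=\int F\rho$, particles move with velocity
$$K_0*\rho-i\nabla\Psi+\beta,\qquad\beta=F(c)-\dot c=O(\Lambda I).$$
Also $|\nabla^k\Psi|\le C\Lambda|X|^{2-k}$ for $k\le2$, and $|\partial_t\Psi|\le C\Lambda^2|X|^2$.

*Step 1: the second moment.* Put $J(t)=\iint\log|X-Y|\,\rho\rho$. Then
$$\frac d{dt}\Big(-\frac J{4\pi}+\int\Psi\rho\Big)=\int\big(\partial_t\Psi+\langle\beta,\nabla\Psi\rangle\big)\rho=O(\Lambda^2I).$$
So $J(t)-J(0)\le C\Lambda^3I$. The density $\rho(0)$ is the symmetric decreasing rearrangement of $\rho(t)$. By Riesz's inequality [LL, Theorem 3.7], $\iint\log_+(2a/|X-Y|)\rho\rho$ is therefore largest at $t=0$. Hence
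$$\iint\log_+\frac{|X-Y|}{2a}\,\rho\rho\le J(t)-J(0)\le C\Lambda^3I.$$
Splitting $\int|X|^2\rho=\frac12\iint|X-Y|^2\rho\rho$ at $|X-Y|=6a$ gives $I\le18a^2+C\varrho^2\Lambda^3I$. Thus $I\le Ca^2$.

*Step 2: the outer mass.* Let $\mathsf m(s)=\sup_t\int_{|X|>s}\rho$, so that $\mathsf m(s)\le Ca^2/s^2$. Put $\mathsf r=|X|e^{-2\pi\Psi}=|X|(1+O(\Lambda\varrho^2))$. Its gradient is orthogonal to $K_0(X)-i\nabla\Psi$, and $|\partial_t\mathsf r|\le C\Lambda^2\varrho^3$.

Let $\varrho/1000\le s\le\varrho/8$, and split $\rho=\rho_{\rm in}+\rho_{\rm out}$ at $|X|=s$. For $|X|\ge2s$, Step 1 gives $|K_0*\rho_{\rm in}-K_0|\le Ca/\varrho^2=C\varrho^3$. So along particle paths in $2s\le|X|\le\varrho$,
$$\dot{\mathsf r}=\langle\nabla\mathsf r,K_0*\rho_{\rm out}\rangle+O(\Lambda^2\varrho^3).\tag{4}$$
Let $\chi$ be a smooth monotone function of $\mathsf r/s$, equal to $0$ for $\mathsf r\le3s$ and to $1$ for $\mathsf r\ge4s$. By (4) and the oddness of $K_0$,
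$$\frac d{dt}\int\chi\rho\le C\Lambda^2\varrho^2\mathsf m(s)+\frac12\iint\langle\nabla\chi(X)-\nabla\chi(Y),K_0(X-Y)\rangle\rho_{\rm out}\rho_{\rm out}.$$
The last term is at most $C\mathsf m(s)^2/\varrho^2\le C\varrho^6\mathsf m(s)$. Since $\int\chi\rho=0$ initially, $\mathsf m(5s)\le C\Lambda^3\varrho^2\mathsf m(s)$. Three iterations from $s=\varrho/1000$ give $\mathsf m(\varrho/8)\le C\Lambda^9\varrho^4a^2$.

*Step 3: the support.* Take $s=\varrho/8$. Then
$$\|K_0*\rho_{\rm out}\|_\infty\le C(\|\rho\|_\infty\mathsf m(s))^{1/2}\le C\Lambda^5\varrho^2.$$
By (4), $\mathsf r$ changes by at most $C\Lambda^6\varrho^2\le C\Lambda^{-2}\varrho$ while a particle is in $\varrho/4\le|X|\le\varrho$. So no particle of the support reaches $|X|=\varrho/2$. ∎

Now take $N+2$ cores $\rho_j$ of radius $a$, with circulations $(\gamma_j)=(\gamma,\dots,\gamma,g,-g)$. Solve the Euler equations with the smooth mean-zero initial vorticity $\sum\gamma_j\rho_j-N\gamma$. Transport each core by the flow lifted to the plane, and let $x_j(t)$ be its centre of mass. The centres are defined for all $t$, and they are jointly continuous in $t$ and the initial centres.

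**Proposition 7.** *Let $a=d^{C_0}$, with $C_0$ a large constant. As long as $t\le1/d$ and the centres have stayed at least $d^2$ apart in $\mathbb T$, each $\rho_j$ is supported within $d^{10}$ of $x_j$, and*
$$\Big|\dot x_j-\sum_{k\ne j}\gamma_kK(x_j-x_k)\Big|\le d^{10}.\tag{5}$$

*Proof.* Near the $j$-th core the velocity is $\gamma_jK_0*\rho_j+F_j$, where
$$F_j=\gamma_jK_1*\rho_j+\sum_{k\ne j}\gamma_kK*\rho_k.$$
Suppose all supports lie within $\varrho=a^{1/5}$ of their centres. Then $F_j$ and its first two derivatives are at most $d^{-C}$ on $B(x_j,2\varrho)$, with $C$ independent of $C_0$. The same holds for $\partial_t\nabla F_j$. Indeed, the self-induced velocity enters it only through integrals $\int\langle\nabla\phi,K_0*\rho_k\rangle\rho_k$, with $\phi$ a derivative of one of the smooth kernels. By symmetrization these are $O(\|\nabla^2\phi\|_\infty)$.

Rescale time by $|\gamma_j|\in[d,1]$, and reflect if $\gamma_j<0$. Lemma 6 then applies with $\Lambda=d^{-C}$, and by continuity the supports stay within $\varrho/2$ of the centres. Finally, $\dot x_j=\int F_j\rho_j$ gives (5), with error $d^{-C}\varrho\le d^{10}$. ∎

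## 7. Steering the dipole

Write the centres as $(z,w_+,w_-)$, and put
$$w=\tfrac12(w_++w_-),\qquad p=w_+-w_-,\qquad e=-ip/|p|,\qquad\kappa=\gamma/g\le g^2.$$
A free dipole moves in the direction $e$ with speed $g/(2\pi|p|)$.

**The itinerary.** In slot $l$, start at the hub. For each leg $\alpha$, make
$$\Big\lfloor\frac\gamma{2gd}\int_{s_l}^{s_{l+1}}c_\alpha\,ds\Big\rfloor\tag{6}$$
round trips along it. Then, if the next slot has a different hub, fly to that hub along one leg. Legs may be translated by elements of $\Gamma$.

This defines a fixed sequence of lifts $Z_n=z_{j_n}+k_n$, $0\le n\le n_*$, with $n_*=\tilde O(1/d)$. Flight $n$ has length $\ell_n(z)=|Z_{n+1}-Z_n|$, which is one of the functions $\ell_\alpha$ of its slot $l(n)$. Put
$$\zeta_n=(Z_n-w)/p.$$
Let $\mathbf 1_j$ be the $j$-th coordinate vector of $\mathbb C^N$.

**The initial data.** The parameter space is
$$\Pi=\{(q,\theta)\in\mathbb C^N\times[-2,2]:\ |q-z^*(0)|\le d^{1/7}\}.$$
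At time $0$ set
$$p=i\,d\,m(q),\qquad z=q-\kappa^{-1}p\,\mathbf 1_{j_0},\qquad\zeta_0=\theta-iR.$$

**Two conservation laws.** While Proposition 7 applies, (5) shows that the impulse $gp+\gamma\sum z_j$ and the Hamiltonian
$$\mathcal H=H(z)-g^2G(p)+g\gamma\sum_j\big(G(w_+-z_j)-G(w_--z_j)\big)$$
change by $\tilde O(d^7)$. Suppose $|p|\le4d$ and $w$ is at distance at least $Rd/10$ from all carriers. Then the last sum contributes $\tilde O(1/R)$, and comparison with time $0$ gives
$$|p|=d\,m(z)\,(1+\tilde O(1/R)).\tag{7}$$
This error does not accumulate with the number of flights.

**Gates.** A compact set $P\subset\Pi$ is *at gate $n$* if it carries a continuous time $t_n\in[0,nd^{1/2}]$ with the following properties.

* The centres stay more than $d^2$ apart on $[0,t_n]$.
* At time $t_n$, we have $\operatorname{Im}\zeta_n=-R$, $|\operatorname{Re}\zeta_n|\le2$ and $d/2\le|p|\le2d$.
* The direction $e(t_n)$ is within angle $1/10$ of a direction that does not depend on the parameter.

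On such a set define
$$q_n=z(t_n)+\kappa^{-1}p(t_n)\mathbf 1_{j_n}=z(t_n)+\tilde O(d).$$
A *crossing* of $P$ is a path in $P$ with $\operatorname{Re}\zeta_n(t_n)=-2$ at one end and $+2$ at the other. The set $\Pi$ is at gate $0$, with $t_0=0$ and $q_0=q$.

**Lemma 8.** *Let $P$ be at gate $n<n_*$, and suppose $|q_n-z^*(s_{l(n)})|\le d^{1/8}$ on $P$. Then there is a compact $P^+\subset P$ at gate $n+1$ such that every crossing of $P$ has a subpath that is a crossing of $P^+$. On $P^+$,*
$$q_{n+1}-q_n=\frac{gd}\gamma\,i\nabla(m\ell_n)(q_n)+\tilde O(d^{6/5}),\tag{8}$$
$$t_{n+1}-t_n=\frac{2\pi d}g\,(m\ell_n)(q_n)+\tilde O(d^{6/5}).\tag{9}$$

*Proof.* By (7), $|p(t_n)|=(1+o(1))d$.

*Step 1: the encounter with $Z_n$.* Write $\zeta=\zeta_n=x+iy$, and put
$$S=\frac1{\frac14-\bar\zeta^2},\qquad\psi=\log\frac{|\zeta-\frac12|}{|\zeta+\frac12|},\qquad\tau=\int_{t_n}^t\frac{g\,dt}{2\pi|p|^2}.$$
We work as long as
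$$\tau\le3R,\quad|y|\le2R,\quad|x|\le5,\quad|\psi|\le10,\quad d/2\le|p|\le2d.$$
These bounds keep $\zeta$ a fixed distance from $\pm\frac12$. The elapsed time is $\tilde O(Rd^2)$. The three points $w_\pm,Z_n$ move by $\tilde O(Rd)$, and the other carriers move by $\tilde O(Rd^2)$. So the separation persists and (5) applies.

The velocities that the three points induce on one another through $K_0$ are
$$\frac i{2\pi\bar p}\Big(-g\pm\frac\gamma{\frac12\mp\bar\zeta}\Big)\ \text{ at }w_\pm,\qquad-\frac{igS}{2\pi\bar p}\ \text{ at }Z_n.$$
The remaining terms in the sum in (5) are values of a single field with Lipschitz constant $\tilde O(1)$. Hence, with primes denoting $d/d\tau$,
$$\frac{p'}p=i\kappa S+\tilde O(d^2),\qquad\zeta'=i\big(1-(1+2\kappa x)S\big)+\tilde O(Rd^2).\tag{10}$$
We have $\psi'=-\operatorname{Re}(\bar S\zeta')$. Up to errors $\tilde O(Rd^2)$, it follows that
$$\psi'=-\operatorname{Im}S,\qquad x'=(1+2\kappa x)\operatorname{Im}S,\qquad(\log|p|)'=-\kappa\operatorname{Im}S.$$
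So $\psi+\frac1{2\kappa}\log(1+2\kappa x)$ and $\log|p|-\kappa\psi$ change by $o(1)$. Thus
$$x+\psi=x(t_n)+o(1),\qquad|p|=(1+o(1))d.\tag{11}$$
Since $|\psi|<\frac12$ when $|x|\ge4$, this gives $|x|<4$ and $|\psi|<7$. Also $|S|\le y^{-2}$, so
$$y'=1+O(y^{-2})+\tilde O(Rd^2)\quad\text{and}\quad y'\ge\tfrac12\qquad\text{for }|y|\ge2.\tag{12}$$
Our working bounds therefore hold until $\tau=3R$ or $y=2R$.

*Step 2: every outgoing direction occurs.* Let $\tau=2R+D$ be the first time at which $y=R$, capped at $5R/2$. By (12), the *delay* $D$ is continuous on $P$. Let $P'$ be the compact set where $D\le10/\kappa$. As $1/\kappa=o(R)$, the level $y=R$ is actually reached on $P'$.

On $P'$, (12) shows that the time spent in $|y|\le2$ is $D+O(1)$. Hence $\int|S|\,d\tau=O(1+|D|)$. Integrating the imaginary parts of (10) gives
$$D=\int(1+2\kappa x)\operatorname{Re}S\,d\tau+o(1),$$
and shows that $p$ turns through the angle
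$$\kappa\int\operatorname{Re}S\,d\tau+o(1)=\kappa D+o(1).\tag{13}$$

Consider a crossing of $P$. At its ends $x(t_n)=\pm2$. Since $x\psi\le0$, (11) shows that $\pm x\ge1.9$ throughout the encounter. Then $|S|\le\frac13$ and $y'\ge\frac12$ throughout, so $D=O(1)$ at both ends.

Suppose the whole crossing lay in $P'$. The change of $\arg(\zeta-\frac12)$ between $y=-R$ and $y=R$ would be continuous along the crossing, and always within $o(1)$ of an odd multiple of $\pi$. But it is $\pi+o(1)$ at one end and $-\pi+o(1)$ at the other. This is impossible.

So the crossing has a subpath in $P'$ along which $D$ goes from $O(1)$ to $10/\kappa$. By (13), the outgoing direction sweeps an angle greater than $9$ along this subpath.

Let $\ell$ and $\hat e$ be the length and direction of $Z_{n+1}-Z_n$ at time $t_n$. The direction $\hat e$ varies by $o(1)$ on $P$. Let $t_{\rm o},p_{\rm o},e_{\rm o}$ be the values of $t,p,e$ when $y=R$. Put $\varphi_0=d^{1/5}$, and let $P''\subset P'$ be the compact set where
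$$e_{\rm o}=\exp(i\varphi)\,\hat e\quad\text{with }|\varphi|\le\varphi_0.$$
We have shown that every crossing has a subpath in $P''$ whose ends have $\varphi=-\varphi_0$ and $\varphi=\varphi_0$.

*Step 3: the flight.* On $P''$ put $\sigma=g(t-t_{\rm o})/(2\pi|p_{\rm o}|)$. We work as long as $\operatorname{Im}\zeta_{n+1}\le-R/2$ and the following bounds hold:

* $\sigma\le2\ell$ and $|p-p_{\rm o}|\le\varphi_0|p_{\rm o}|/10$;
* $|w-Z|\ge R|p_{\rm o}|/4$ for every lift $Z$;
* the carriers are at least $r/4$ apart.

By (5), $\dot w=-gK(p)+\tilde O(1/(Rd))$, and the carriers have speed $\tilde O(1/(R^2d))$. Since $\tilde O(1/R)=o(\varphi_0)$, every lift satisfies
$$\Big|\frac{d(w-Z)}{d\sigma}-e_{\rm o}\Big|\le\frac{\varphi_0}5.\tag{14}$$
Consequently $\int|w-Z|^{-2}d\sigma=O(1/(Rd))$, and so $\int\operatorname{dist}_{\mathbb T}(w,z_j)^{-2}dt=\tilde O(1/R)$.

Both $\dot p$ and the velocity induced by the dipole at any carrier are $\tilde O\big(d\sum_j\operatorname{dist}_{\mathbb T}(w,z_j)^{-2}\big)$. Therefore
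$$p-p_{\rm o}=\tilde O(d/R),\qquad z(t)-z(t_{\rm o})=-\frac i\gamma\nabla H(q_n)(t-t_{\rm o})+\tilde O(d/R).\tag{15}$$
During the encounter the other carriers moved by $\tilde O(Rd^2)$. So conservation of impulse gives
$$z(t_{\rm o})-z(t_n)=-\kappa^{-1}(p_{\rm o}-p(t_n))\mathbf 1_{j_n}+\tilde O(Rd^2).\tag{16}$$
From (14) and (16),
$$|Z_{n+1}-w-\ell\hat e+\sigma e_{\rm o}|\le\sigma\varphi_0/5+O(Rd).\tag{17}$$
In particular,
$$-|p|\operatorname{Im}\zeta_{n+1}=\langle Z_{n+1}-w,e\rangle=\ell-\sigma+O(\varphi_0),$$
and so $\sigma\le\ell+O(\varphi_0)$.

All three listed bounds now improve. The bounds on $p$ and on the carriers improve by (15). The distance from $w$ to $Z_n$ is at least $R|p_{\rm o}|$ by (14). Its distance to $Z_{n+1}$ is at least $R|p|/2$. Finally, $w$ stays within $O(\varphi_0)$ of the leg, so (T) keeps it at distance at least $\vartheta/(2B_0)$ from all other lifts. The flight therefore continues until $\operatorname{Im}\zeta_{n+1}=-R/2$.

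Let $t_{n+1}$ be the first time after $t_{\rm o}$ at which $\operatorname{Im}\zeta_{n+1}=-R$. At this time $\sigma=\ell+O(\varphi_0)$ and $|Z_{n+1}-w|=O(\varphi_0)$. So $Z_{n+1}$ is the nearest lift, and $|dp/d\sigma|=\tilde O(d^2|Z_{n+1}-w|^{-2})$. It follows that
$$\frac d{d\sigma}\big(\langle Z_{n+1}-w,e\rangle-R|p|\big)=-1+O(\varphi_0)+\tilde O(1/R)<0.$$
By this transversality, $t_{n+1}$ is continuous on $P''$.

At time $t_{n+1}$ we have $|p|\operatorname{Re}\zeta_{n+1}=\langle Z_{n+1}-w,ie_{\rm o}\rangle+O(\varphi_0^2)$. So (17) gives
$$\big|\,|p|\operatorname{Re}\zeta_{n+1}+\ell\sin\varphi\,\big|\le\ell\varphi_0/4.$$
For $\varphi=\pm\varphi_0$, the values of $\operatorname{Re}\zeta_{n+1}$ thus have opposite signs and modulus greater than $2$. Hence
$$P^+=\{\text{parameters in }P'':\ |\operatorname{Re}\zeta_{n+1}(t_{n+1})|\le2\}$$
is at gate $n+1$ and has the required crossing property.

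*Step 4: the increments.* By (7) and (15), both $p_{\rm o}$ and $p(t_{n+1})$ equal $i\,d\,m(q_n)\hat e+\tilde O(d^{6/5})$. Together with $\sigma=\ell+O(\varphi_0)$, this gives (9). By (15), (16) and the definition of $q_n$,
$$q_{n+1}-q_n=\kappa^{-1}p_{\rm o}(\mathbf 1_{j_{n+1}}-\mathbf 1_{j_n})-\frac i\gamma\nabla H(q_n)(t_{n+1}-t_n)+\tilde O(d^{6/5}).$$
Up to the same error, the first term is $\frac{gd}\gamma\,im\nabla\ell_n$ and the second is $\frac{gd}\gamma\,i\ell_n\nabla m$. This proves (8). ∎

## 8. Proof of Theorem 1

**Nested parameter sets.** Put $P_0=\Pi$. Given $P_n$, apply Lemma 8 to the part of $P_n$ where $|q_n-z^*(s_{l(n)})|\le d^{1/8}$, and call the resulting set $P_{n+1}$. Define the compact set
$$\mathcal Z=P_{n_*}\cup\bigcup_{n<n_*}\big\{\text{parameters in }P_n:\ |q_n-z^*(s_{l(n)})|\ge d^{1/8}\big\}.$$
Every path in $\Pi$ from $\{\theta=-2\}$ to $\{\theta=2\}$ meets $\mathcal Z$. Indeed, a path avoiding $\mathcal Z$ would, by induction, contain a crossing of every $P_n$, including $P_{n_*}$.

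Define $F=-\operatorname{dist}(\cdot,\mathcal Z)$ on those components of $\Pi\setminus\mathcal Z$ that meet $\{\theta=-2\}$, and $F=\operatorname{dist}(\cdot,\mathcal Z)$ elsewhere. Then $F$ is continuous and vanishes exactly on $\mathcal Z$. Moreover $F\le0$ for $\theta=-2$, and $F\ge0$ for $\theta=2$.

**The error in one slot.** Let $n_l$ be the first flight of slot $l$, with $n_L=n_*$. A slot has $\tilde O(\Delta/d)$ flights, so $q_n$ varies by $\tilde O(\Delta)$ within it. Sum (8) over the slot and use (6). The rounding in (6) and the change of hub contribute $\tilde O(d)$. On $P_{n_{l+1}}$ we obtain
$$q_{n_{l+1}}=q_{n_l}+\int_{s_l}^{s_{l+1}}i\nabla\mathcal A(q_{n_l},s)\,ds+\tilde O(d^{1/5}\Delta)=\Phi_l(q_{n_l})+\tilde O(d^{1/5}\Delta).$$
In the same way, (9) and (2) give
$$t_{n_{l+1}}-t_{n_l}=\Delta\,(1+\tilde O(d^{1/8})).\tag{18}$$
Thus $\varepsilon_l=q_{n_{l+1}}-\Phi_l(q_{n_l})$ is continuous on $P_{n_{l+1}}$ and bounded by $d^{1/6}\Delta$. By Tietze's theorem it extends continuously to $\Pi$ with the same bound.

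**The fixed point.** Let $\operatorname{pr}$ be the nearest-point projection of $\mathbb R$ onto $[-2,2]$. By Lemma 5,
$$(q,\theta)\mapsto\big(\Theta(\varepsilon(q,\theta)),\ \operatorname{pr}(\theta-F(q,\theta))\big)$$
maps $\Pi$ continuously into itself. By Brouwer's theorem it has a fixed point. The signs of $F$ on the two faces force $F=0$ there. So the fixed point lies in $\mathcal Z$, and $q=\Theta(\varepsilon)$.

Suppose this parameter belongs to $P_n$ with $n<n_*$. For $l\le l(n)$, the points $q_{n_l}$ obey the recursion of Lemma 5, so $q_{n_l}=\hat q_l$. Hence
$$|q_n-z^*(s_{l(n)})|\le d^{1/7}+\tilde O(\Delta)<d^{1/8}.$$
By the definition of $\mathcal Z$, the parameter must therefore lie in $P_{n_*}$.

Let $u$ be the corresponding smooth Euler solution, and put $t_*=t_{n_*}$. Lemma 5 and (18) give
$$|z(0)-z^*(0)|+|z(t_*)-z^*(T)|+|t_*-T|=\tilde O(d^{1/8}).\tag{19}$$

**The energy norm.** At time $0$, the energy $\frac12\|u\|_2^2$ equals $\mathcal H$ plus the self-energies of the cores, up to $O(d)$. The self-energies sum to
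$$O\big((N\gamma^2+g^2)\log(1/a)\big)=O(g),$$
because $\log(1/a)=C_0/g$. By (b), $\mathcal H=\frac12+O(g^2\log(1/d))=\frac12+O(g)$. Thus
$$\|u(t)\|_2^2=1+O(g)\quad\text{for all }t.$$

Test the vorticity of $u$ against the mean-zero stream functions of $u_0$ and $u_1$. By (d), (19) and Proposition 7,
$$\int\langle u(0),u_0\rangle=1+O(g),\qquad\int\langle u(t_*),u_1\rangle=1+O(g).$$
The Euler equations give $|\frac d{dt}\int\langle u,u_1\rangle|\le\|\nabla u_1\|_\infty\|u\|_2^2$. So we may replace $t_*$ by $T$. Expanding the squares yields
$$\|u(0)-u_0\|_2^2+\|u(T)-u_1\|_2^2=O(g)=O(T^{-1/72}).\qquad∎$$

## 9. Proof of the Corollary

Smooth fields are dense in each shell. So for any two points $u_0,u_1$ of a shell, Theorem 1 gives smooth solutions that start arbitrarily near $u_0$ and pass arbitrarily near $u_1$, at arbitrarily late times.

Part 2 follows by continuity. For part 1, take $u_0$ in the given subset and $u_1$ outside it. The translates of a non-constant field form a compact, hence proper, subset of its shell.

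For part 3 we combine Theorem 1 with the Baire argument of [G]. We use the weak–strong estimate (see [Li, §4.4] and [G]): if $u$ is smooth and $v$ is admissible, then
$$\|v(t)-u(t)\|_2\le A_u(t)\|v(0)-u(0)\|_2,\qquad A_u(t)=\exp\int_0^t\|\nabla u\|_\infty.\tag{20}$$

Let $(b_k)$ be a dense sequence in $\Sigma$. Consider all smooth solutions $u$ in $\Sigma$ and times $T\ge n$ with $\|u(T)-b_k\|_2<1/n$. Let $O_{k,n}$ be the union of the corresponding open balls in $\Sigma$ with centre $u(0)$ and radius $1/(nA_u(T))$.

The set $O_{k,n}$ is open. It is dense by Theorem 1, since a rescaling $\lambda u(\lambda t)$ with $\lambda$ near $1$ puts the solutions exactly in $\Sigma$. So $\bigcap_{k,n}O_{k,n}$ is residual.

Let $v_0$ lie in this intersection, with associated solutions $u^{k,n}$ and times $T_{k,n}$. Apply (20) to $u^{1,n}$ and $u^{1,n'}$, using the smaller of their two factors $A$. This gives
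$$\|u^{1,n}(t)-u^{1,n'}(t)\|_2\le\frac1n+\frac1{n'}\qquad\text{for }t\le\min(n,n').$$
So $u^{1,n}$ converges in $L^2$, locally uniformly in time, to a weak solution $v$ with values in $\Sigma$ and $v(0)=v_0$.

By (20), every admissible solution with datum $v_0$ is within $1/n$ of $u^{k,n}$ on $[0,T_{k,n}]$. Taking $k=1$ proves uniqueness. For general $k$ we get $\|v(T_{k,n})-b_k\|_2<2/n$ with $T_{k,n}\ge n$, which proves the density statement. ∎

## References

[A] V. I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, *Sov. Math. Dokl.* 6 (1965).

[Ar] H. Aref, Motion of three vortices, *Phys. Fluids* 22 (1979).

[BM] J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, *Publ. Math. IHÉS* 122 (2015).

[BoM] S. Bolotin, R. MacKay, Periodic and chaotic trajectories of the second species for the $n$-centre problem, *Celest. Mech. Dyn. Astron.* 77 (2000).

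[Bu] G. R. Burton, Global nonlinear stability for steady ideal fluid flow in bounded planar domains, *Arch. Ration. Mech. Anal.* 176 (2005).

[CPR] E. Caglioti, M. Pulvirenti, F. Rousset, On a constrained 2-D Navier–Stokes equation, *Comm. Math. Phys.* 290 (2009).

[DG] J. Dorsz, O. Glass, Exact controllability of the vortex system by means of a single vortex, arXiv:2209.06483.

[DS] C. De Lellis, L. Székelyhidi, On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).

[G] L. Galeati, The 2D Euler equations are well-posed for generic initial data in $L^2$, arXiv:2604.14100.

[L] Z. Lin, Nonlinear instability of ideal plane flows, *Int. Math. Res. Not.* (2004), no. 41.

[Li] P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, vol. 1, Oxford, 1996.

[LL] E. Lieb, M. Loss, *Analysis*, 2nd ed., AMS, 2001.

[M] D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.

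[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge, 2002.

[MP] C. Marchioro, M. Pulvirenti, Vortices and localization in Euler flows, *Comm. Math. Phys.* 154 (1993).

[S1] A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid, *Journées Équations aux dérivées partielles* (1999), arXiv:math/0003233.

[S2] A. Shnirelman, On the control of fluid flows by small forces, seminar abstract, Courant Institute.

[Su] I. Suleiman, Dense orbits for scale-invariant rotationally symmetric solutions of the 2D Euler equations, arXiv:2609.20674.

[W] F. Wegner, Bounds on the density of states in disordered systems, *Z. Phys. B* 44 (1981).

[WWZ] F. Wang, G. Wang, B. Zuo, On the positive constant in Arnold's second stability theorem for a bounded domain, arXiv:2505.06807.

[WWZh] F. Wang, G. Wang, X. Zhu, Quantitative stability of first Laplacian eigenstates for the incompressible Euler equation on a flat 2-torus, arXiv:2606.12973.

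[WZ1] G. Wang, B. Zuo, An extension of Arnold's second stability theorem in a multiply-connected domain, arXiv:2208.10697.

[WZ2] G. Wang, B. Zuo, Nonlinear stability of sinusoidal Euler flows on a flat two-torus, arXiv:2210.01405.
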